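\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linktocpage]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{mainprop}[maintheorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\rat}{\dashrightarrow}
\newcommand{\tc}{\tilde{c}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Hom}{Hom}
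\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}

\title[Hypersurfaces with isomorphic complements]{Birational types of hypersurfaces with isomorphic complements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We ask whether the complement of an irreducible hypersurface of $\PP^n$, over an algebraically closed field of any characteristic, determines its birational type.

We show that it does not for any sufficiently large $n$, not even up to stable birational equivalence. For $n=3$ we show that it does, without any assumption on the degree or the singularities. More generally, we answer a question of Gromov in dimension three and in every characteristic: two closed subsets of a threefold that have isomorphic complements are piecewise isomorphic. The dimension three is optimal over every algebraically closed field.
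\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $\kk$ be an algebraically closed field of arbitrary characteristic. By a variety we mean a reduced separated $\kk$-scheme of finite type. Two varieties are \emph{piecewise isomorphic} if they have finite partitions into locally closed subvarieties that are isomorphic in pairs. For a homogeneous polynomial $f$, we write $\PP^n_f$ for the complement of its zero locus $V(f)\subseteq\PP^n$.

Let $H,H'\subseteq\PP^n$ be irreducible hypersurfaces such that $\PP^n\setminus H\simeq\PP^n\setminus H'$. The complement problem asks how much $H$ and $H'$ have in common. In decreasing order of strength:
\begin{enumerate}
\item\label{Q1} Are $H$ and $H'$ isomorphic?
\item\label{Q2} Are $H$ and $H'$ piecewise isomorphic?
\item\label{Q3} Are $H$ and $H'$ stably birational?
\end{enumerate}

The answer to the first question is negative, by \cite{Bla09,Hem19} for $n=2$ and by the work of Blanc, Poloni and van Santen \cite{BPvS} for $n\ge3$. The hypersurfaces in these examples are all rational. The two other questions are instances of a question of Gromov \cite[3.G$'''$]{Gro99}, who asked how far from birational two subvarieties with isomorphic complements can be.

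For $n=2$, Question~(\ref{Q2}) has a positive answer, since birational maps of surfaces factor into blow-ups and blow-downs. For $n=3$, Lamy and Sebag \cite{LaSe12} gave a positive answer over $\mathbb{C}$. In arbitrary characteristic, a positive answer is obtained in \cite[Theorem~C]{BPvS} for cubic surfaces, and for normal rational surfaces that are resolved by trees of smooth rational curves.

In higher dimension, the motivic invariants of Lin and Shinder \cite{LS24} show that arbitrary closed subsets of $\PP^n$ with isomorphic complements need not be piecewise isomorphic. For irreducible hypersurfaces, an example in $\PP^4_{\mathbb{C}}$ is implicit in the work of Hassett and Lai, whose Cremona transformation contracts a single hypersurface \cite[Proposition~2.3]{HL18}. This isomorphism of complements does not preserve $\OO(1)$, so that taking cones does not carry it to all higher dimensions. We show that Question~(\ref{Q3}) has a negative answer in all large dimensions and in all characteristics.

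\begin{maintheorem}\label{ThmA}
There is an integer $n_0$ such that, for each algebraically closed field $\kk$ and each $n\ge n_0$, there are irreducible hypersurfaces $H,H'\subseteq\PP^n_\kk$ that have isomorphic complements but are not stably birational.
\end{maintheorem}

The proof is completed in \S\ref{Sub.ProofA}. It applies for instance to each $n\ge219$ such that $n+1$ is prime to $30$. It starts from the twisted elliptic quintics used in \cite{SZ20,LS24,LS25}, and then compares two vector bundles over a common base, in the spirit of Danielewski's construction.

In dimension three, we answer Question~(\ref{Q2}) and Gromov's question completely.

\begin{maintheorem}\label{ThmB}
Let $X$ be a variety of dimension at most $3$ over an algebraically closed field, and let $Z,Z'\subseteq X$ be closed subvarieties. If $X\setminus Z$ and $X\setminus Z'$ are isomorphic, or only piecewise isomorphic, then $Z$ and $Z'$ are piecewise isomorphic.

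In particular, any two surfaces of $\PP^3$ or of $\A^3$ with isomorphic complements are piecewise isomorphic.
\end{maintheorem}

The proof is completed in \S\ref{Sub.ProofB}. Theorem~\ref{ThmB} is new in positive characteristic, already for $X=\PP^3$. In characteristic zero, it follows from the vanishing of the motivic invariant of threefolds \cite[Theorem~1.1]{LS25}, which extends \cite{LaSe12}, and from the theorem of Larsen and Lunts \cite{LL03}. Theorem~\ref{ThmB} implies this vanishing in every characteristic, and thus proves \cite[Conjecture~1.6]{LS25} for all algebraically closed fields.

The proofs in characteristic zero use weak factorisation, polarised intermediate Jacobians, and the classification of Sarkisov links of surfaces over perfect fields \cite{LSZ23}. We use none of these. We keep from \cite{LS25} the distinction between horizontal and vertical divisors. From Clemens--Griffiths \cite{CG72} and Murre \cite{Mur73} we keep the principle that positivity forces uniqueness of decompositions.

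The bound on the dimension in Theorem~\ref{ThmB} cannot be improved.

\begin{mainprop}\label{PropC}
For each algebraically closed field $\kk$ and each $n\ge4$, there are reducible hypersurfaces of $\PP^n_\kk$ that have isomorphic complements but are not piecewise isomorphic.
\end{mainprop}

This is known from \cite{LS24,LS25} if $n\ge5$ or if the characteristic is zero. The general case is a by-product of our construction, see \S\ref{Sub.ProofA}.

Two problems remain open here. We do not know whether Theorem~\ref{ThmA} holds with $n_0=4$. We also do not know whether all surfaces with the same class in the full Grothendieck ring of varieties are piecewise isomorphic \cite[Question~1.2]{LL03}. Our result covers the equalities that follow from relations of dimension at most three.

\section{Lift from weighted projective spaces}

Our examples first appear in weighted projective spaces of dimension six. The two lemmas of this section move them to ordinary projective spaces.

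\begin{lemma}\label{Lem.Subst}
Give the variables $s_0,s_1$ the weight $a\in\{1,2,3\}$, and give $x_0,\dots,x_4$ weights that are larger than $a$, prime to $a$, and all congruent modulo $a$. Let
\[
F\in(s_0,s_1)\cap(x_0,\dots,x_4)\subseteq\kk[s_0,s_1,x_0,\dots,x_4]
\]
be non-zero and weighted homogeneous of degree $d$, with irreducible zero locus $Z\subseteq\A^7$.

Then, for each $n\ge219$, there is a form $f$ of degree $d$ on $\PP^n$ such that $V(f)$ is irreducible and stably birational to $Z$, and such that $\PP^n_f$ is the total space of a vector bundle over the smooth affine variety $V=(\A^7\setminus Z)/\Gm$.
\end{lemma}

\begin{proof}
The assumptions on the weights imply that $\Gm$ acts freely on $\A^7\setminus Z$.

We use the following operation. Let $z_1,\dots,z_r$, with $r\ge2$, be variables of the same weight $w$ such that $F\in(z_1,\dots,z_r)$. Let $v$ be another variable, of weight $w'+jw$ with $w',j\ge1$. We replace $v$ in $F$ by
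\[
u_1z_1^j+\dots+u_rz_r^j,
\]
where the $u_i$ are new variables of weight $w'$. Outside $\{z_1=\dots=z_r=0\}$, which has codimension at least two in both affine spaces, the corresponding morphism is an equivariant torsor under a vector bundle. Hence the zero locus remains irreducible and keeps its stable birational type. Moreover, the new quotient is a torsor under a vector bundle over the old one. As the latter is affine, the torsor is trivial.

If $a=1$, we apply this to each $x_i$, with $z=(s_0,s_1)$, and obtain $12$ variables of weight one. If $a\ge2$, we first replace the $x_i$, using $z=(s_0,s_1)$, by ten variables $u$ of a common weight $w<a$. The new polynomial lies in the ideal generated by these. Using $z=u$, we then replace $s_0,s_1$ by twenty variables $u'$ of weight one. If $w=2$, we finally use $z=u'$ to replace the $u$ by $200$ variables of weight one. In all cases we end with at most $220$ variables, all of weight one. We add further variables of weight one, that do not occur in the polynomial, until there are $n+1$ of them.

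Thus $\PP^n_f\to V$ is a composition of vector bundles. By Lindel's theorem \cite{Lin81}, a vector bundle on the total space of a vector bundle over a smooth affine variety is pulled back from that variety. So the composition is a vector bundle.
\end{proof}

\begin{lemma}\label{Lem.Bundles}
Let $n\ge13$ and let $f,g$ be forms of degree $d$ such that $\PP^n_f$ and $\PP^n_g$ are the total spaces of vector bundles $\mathcal{E}$ and $\mathcal{E}'$ over the same smooth affine variety $V$ of dimension $6$. If $\gcd(60^6d,d^6)$ divides $n+1$, then $\PP^n_f\simeq\PP^n_g$.
\end{lemma}

\begin{proof}
Let $L$ be the restriction of $\OO(1)$ to the zero section $V\subseteq\PP^n_f$. Then $L^{d}$ is trivial, and the Euler sequence gives
\[
[\mathcal{E}]+[T_V]=(n+1)[L]-1\quad\text{in }K_0(V).
\]
The element $\xi=[L]-1$ satisfies $\xi^7=0$, as $\dim V=6$. From $(1+\xi)^d=1$ we get
\[
d\xi=-\sum_{j=2}^6\binom{d}{j}\xi^j .
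\]
Iterating this relation gives $d^6\xi=0$. Since $d$ divides $j\binom dj$, it divides $60\binom dj$ for $1\le j\le6$. So $60d\xi\in d\xi^2\ZZ[\xi]$, and iterating gives $60^6d\xi=0$. Hence $(n+1)\xi=0$ and $[\mathcal{E}]=n-[T_V]$.

The same holds for $\mathcal{E}'$. The two bundles are thus stably isomorphic, of rank $n-6>\dim V$. By the cancellation theorem of Bass \cite[Ch.~IV, \S3]{Bas68}, they are isomorphic.
\end{proof}

\section{Non-birational hypersurfaces with isomorphic complements}

\subsection{An explicit family of Cremona transformations}

The following formulas give a family of quadro-cubic transformations of $\PP^4$ \cite{CK89}. Their base curves are $\mu_5$-twists of an elliptic quintic, as in \cite{Fis01}.

For parameters $\lambda,A,B$, consider the alternating matrix
\[
M(x)=\begin{pmatrix}
0&x_4&x_3&\lambda x_2&Ax_1\\
-x_4&0&x_2&x_1&Ax_0\\
-x_3&-x_2&0&x_0&Bx_4\\
-\lambda x_2&-x_1&-x_0&0&Bx_3\\
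-Ax_1&-Ax_0&-Bx_4&-Bx_3&0
\end{pmatrix}.
\]
Its signed Pfaffians of size four are
\begin{align*}
p_0&=Ax_0^2+B(x_2x_3-x_1x_4), & p_1&=-Ax_0x_1-B(x_3^2-\lambda x_2x_4),\\
p_2&=A(x_1^2-\lambda x_0x_2)+Bx_3x_4, & p_3&=A(x_0x_3-x_1x_2)-Bx_4^2,\\
p_4&=x_0x_4-x_1x_3+\lambda x_2^2 .
\end{align*}
We have $M(x)p(x)=0$, and $p(x)$ spans the kernel of $M(x)$ if $p(x)\neq0$. Each component of the scheme $\{p=0\}$ has codimension at most three. If this scheme is a curve, it is connected and linearly normal, of degree five and arithmetic genus one \cite{BE77}.

\begin{lemma}\label{Lem.Elambda}
Let $E_\lambda\subseteq\PP^4$ be the scheme $\{p=0\}$ for $A=B=1$. For general $\lambda\in\kk$, it is a smooth curve whose $j$-invariant is neither $0$ nor $1728$.
\end{lemma}

\begin{proof}
In the chart $x_0=1$, the scheme $E_0$ is given by $x_1=-x_3^2$, $x_4=-x_3^3$ and $x_2x_3=x_3^5-1$, and is thus isomorphic to $\A^1\setminus\{0\}$. The only point of $E_0$ with $x_0=0$ is $[0:0:1:0:0]$.

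At this point, set $x_2=1$ and regard $\lambda$ as a variable. The equations $p_0=p_3=0$ express $x_1$ and $x_3$ as power series of order at least two in $x_0,x_4$. The equation $p_4=0$ then becomes $\lambda=-x_0x_4+(\text{higher order terms})$. These three equations define a smooth surface germ. By the bound on the codimension, this germ is the total space of the family.

So $E_0$ is a rational curve with one node, and the family smooths it. In particular, $j(E_\lambda)$ has a pole at $\lambda=0$ and is not constant.
\end{proof}

We fix $\lambda\neq0$ as in Lemma~\ref{Lem.Elambda} and an integer $e\ge3$. We choose forms $A,B\in\kk[s_0,s_1]$ of degree $e$ such that $\Sigma=V(AB)\subseteq\PP^1$ consists of $2e$ distinct points and is not preserved by any non-trivial automorphism of $\PP^1$. A general choice has these properties.

Let $y=(y_0,\dots,y_4)^T$ and define the matrix $N(y)$ by $N(y)x=M(x)y$. Let $\varepsilon_0,\dots,\varepsilon_4$ be the standard basis. Then $p(\varepsilon_0)=A\varepsilon_0$ and $p(\varepsilon_4)=-B\varepsilon_3$. The first and the fourth columns of $M$ show that
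\begin{equation}\label{Eq.rank}
\operatorname{rank}N(p(\varepsilon_0))=4\ \text{ if }A\ne0,\qquad \operatorname{rank}N(p(\varepsilon_4))=4\ \text{ if }B\ne0 .
\end{equation}
As $y^TN(y)=0$, the adjugate of $N(y)$ is $r(y)y^T$ for a vector $r$ of cubic forms in $y$, and $N(y)r(y)=0$. Since $N(p(x))x=0$ and $M(r(y))y=0$, there are polynomials $F\in\kk[s,x]$ and $G\in\kk[s,y]$ with
\[
r(p(x))=F\cdot x,\qquad p(r(y))=G\cdot y .
\]
Computing $p(r(p(x)))$ and $r(p(r(y)))$ in two ways, we find $G(s,p(x))=F^2$ and $F(s,r(y))=G^3$.

We give $s_0,s_1$ the bidegree $(1,0)$ and the $x_i$ the bidegree $(0,1)$. These are coordinates on $P=\PP^1\times\PP^4$. Similarly, let $P'$ be the $\PP^4$-bundle over $\PP^1$ with coordinates $s_0,s_1$ of bidegree $(1,0)$, $y_0,\dots,y_3$ of bidegree $(e,1)$, and $y_4$ of bidegree $(0,1)$.

The first four rows of $N(y)$ have bidegree $(e,1)$, so $r$ has bidegree $(4e,3)$. Hence $F$ has bidegree $(4e,5)$ and $G$ has bidegree $(8e,5)$. The above identities show that $p$ and $r$ define inverse isomorphisms over $\PP^1$ between $U=P\setminus V(F)$ and $P'\setminus V(G)$. With this identification,
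\begin{equation}\label{Eq.Pic}
\OO_{P'}(i,j)|_U\simeq\OO_P(i,2j)|_U\qquad\text{and}\qquad\OO_P(4e,5)|_U\simeq\OO_U .
\end{equation}
By \eqref{Eq.rank}, neither $V(F)$ nor $V(G)$ contains a fibre over $\PP^1$.

\subsection{The birational types of the two hypersurfaces}

Let $K=\kk(\PP^1)$ and let $C\subseteq\PP^4_K$ be the generic fibre of $\{p=0\}\subseteq P$. If $AB\neq0$, the substitution $x_i\mapsto u^ix_i$ with $u^5=A/B$ identifies $\{p=0\}$ with $E_\lambda$. So $C$ is a smooth curve of genus one with good reduction outside $\Sigma$, and its Jacobian $J$ has no automorphisms other than $\pm1$.

We write $C'=\Pic^2_C$, and we denote by $S,S'\to\PP^1$ the relatively minimal elliptic surfaces with generic fibres $C,C'$. Let $Q=V(p_4)\subseteq\PP^4$, which is a smooth quadric in every characteristic.

\begin{lemma}\label{Lem.Types}
The generic fibres over $\PP^1$ of
\[
V(F),\qquad V(G),\qquad V(F)\cap V(p_4),\qquad V(G)\cap V(y_4)
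\]
are irreducible and are birational to $C'\times\PP^2$, $C\times\PP^2$, $C'\times\PP^1$ and $C\times\PP^1$, respectively.
\end{lemma}

\begin{proof}
We work over $K$. Let $\Gamma\to\PP^4$ be the blow-up of $C$, with exceptional divisor $E$, and let $\sigma\colon\Gamma\to\PP^4$ be the birational morphism given by $p$. As $\Gamma$ has Picard rank two, the exceptional locus of $\sigma$ is a prime divisor $D$.

Suppose that $x\notin C$ and $F(x)=0$. Then $N(p(x))$ has rank at most three, and its kernel defines a linear space of positive dimension through $x$ that is contracted by $p$. It follows that both $\{F\ne0\}$ and $\{G\neq0\}$ are identified with $\Gamma\setminus(D\cup E)$. As $V(F)$ and $V(G)$ are hypersurfaces, they are the birational images of $D$ and of $E$. In particular, $V(G)$ is birational to $C\times\PP^2$.

The preimage of $V(y_4)$ under $\sigma$ is the blow-up of $Q$ along $C$. So $V(G)\cap V(y_4)$ is the birational image of its exceptional divisor, which is a $\PP^1$-bundle over $C$.

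Let $\mathcal{S}\to\Sym^2C$ be the $\PP^1$-bundle of secant lines. Each subscheme of length four of $C$ spans a $\PP^3$, so $\mathcal{S}\to\PP^4$ is an embedding outside the preimage of $C$. As $p$ contracts the secant lines, the image of $\mathcal{S}$ is $V(F)$.

A geometric fibre of $\Sym^2C\to C'$ is a pencil of degree two, whose secants sweep out a cubic scroll. This scroll is not contained in $Q$, as surfaces in $Q$ have even degree. So $Q$ cuts out on it the bisection $C$, of degree five, and exactly one line of the ruling. The secants contained in $Q$ therefore form a section of $\Sym^2C\to C'$. This shows that $V(F)\cap Q$ is birational to $C'\times\PP^1$. It also shows that $\Sym^2C$ is birational to $C'\times\PP^1$, and thus that $V(F)$ is birational to $C'\times\PP^2$.
\end{proof}

\begin{lemma}\label{Lem.NotBir}
The surfaces $S$ and $S'$ are not stably birational, and neither is stably rational.
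\end{lemma}

\begin{proof}
We first show that $\Sigma$ is the set of places of $K$ at which $C$ has no local point. Outside $\Sigma$, local points exist by Hensel's lemma. At a zero of $B$, take a local point with integral coordinates, not all divisible by a uniformiser $t$. The equations $p_0,p_2,p_4$ modulo $t$ show successively that $t$ divides $x_0,x_1,x_2$. The equations $p_1,p_3$ modulo $t^2$ then show that $t$ divides $x_3,x_4$, a contradiction. At a zero of $A$, we use in the same way $p_3,p_1,p_4$ and then $p_2,p_0$.

Hence $[C]\in H^1(K,J)$ has order five. As $[C']=2[C]$, the curve $C'$ also fails to have local points exactly at $\Sigma$. So $S$ and $S'$ have $2e\ge6$ multiple fibres. In the canonical bundle formula \cite[Theorem~2]{BM77}, each of them contributes at least $\frac12$ to the degree on the base, and $\chi(\OO)\ge0$. This degree is thus at least $e-2>0$. Consequently both surfaces have Kodaira dimension one, and on both the ratios of pluricanonical forms generate $K$.

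The global sections of $(\Omega^2)^{\otimes i}$ are birational invariants of smooth projective varieties. On $S\times\PP^m$ they are the pull-backs of the $i$-canonical forms of $S$, as no positive tensor power of $\Omega^1_{\PP^m}$ has a non-zero section. The same holds for $S'$. So neither surface is stably rational, and a birational map $S\times\PP^m\rat S'\times\PP^m$ induces an automorphism $\tau$ of $\PP^1$.

Since rational maps from $\PP^m$ to a smooth curve of genus one are constant, such a map gives $C\simeq\tau^*C'$. Then $\tau$ preserves $\Sigma$ and is the identity. It follows that $2[C]=\pm[C]$, which is impossible for an element of order five.
\end{proof}

\subsection{Counterexamples in projective spaces}\label{Sub.ProofA}

\begin{proposition}\label{Prop.Counter}
Let $d\ge220$ be an integer that is not divisible by $6$, and let $n+1$ be a positive multiple of $\gcd(60^6d,d^6)$. Then there are irreducible hypersurfaces of $\PP^n$ that have isomorphic complements but are not stably birational.
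\end{proposition}

\begin{proof}
Set $(a,a',m)=(2,1,0)$ if $d$ is odd, and $(a,a',m)=(1,3,1)$ otherwise. Choose $e\in\{3,\dots,7\}$ such that $d=4ea+5b$ for an integer $b$, and set $b'=b-4em$. Then
\[
2a'-a=5m,\quad d=8ea'+5b',\quad b\ge b'>3,\quad \gcd(a,b)=\gcd(a',b')=1 .
\]
We take $F$ and $G$ as above, for this value of $e$. The polynomial $F$ has degree $d$ if the $s_i$ have weight $a$ and the $x_i$ have weight $b$. The polynomial $G$ has degree $d$ if the $s_i$ have weight $a'$, the variables $y_0,\dots,y_3$ have weight $b'+ea'$, and $y_4$ has weight $b'$.

The hypersurfaces $V(F)\subseteq P$ and $V(G)\subseteq P'$ contain no fibre. By Lemma~\ref{Lem.Types}, they are irreducible and stably birational to $S'$ and $S$. The same then holds for the zero loci in $\A^7$. In view of their bidegrees, both $F$ and $G$ satisfy the assumptions of Lemma~\ref{Lem.Subst}.

The quotients $\{F\ne0\}/\Gm$ and $\{G\neq0\}/\Gm$ are the $\Gm$-torsors over $U$ associated with $\OO_P(b,-a)$ and $\OO_{P'}(b',-a')$. As
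\[
(b,-a)-(b',-2a')=m\cdot(4e,5),
\]
they are isomorphic by \eqref{Eq.Pic}. Lemma~\ref{Lem.Subst} thus gives forms $f,g$ of degree $d$ such that $\PP^n_f$ and $\PP^n_g$ are vector bundles over the same smooth affine sixfold. These complements are isomorphic by Lemma~\ref{Lem.Bundles}. The irreducible hypersurfaces $V(f)$ and $V(g)$ are not stably birational, by Lemma~\ref{Lem.NotBir}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmA}]
Only finitely many positive integers have no prime power divisor $q\ge220\cdot60^6$. If such a $q$ divides $n+1$, set $d=q/\gcd(q,60^6)$. This is a prime power with $d\ge220$, and $\gcd(60^6d,d^6)$ divides $q$. So Proposition~\ref{Prop.Counter} applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PropC}]
Let $Y=\PP^1\times Q\subseteq P$ and let $Y'=V(y_4)\simeq\PP^1\times\PP^3$. We identify $Y\setminus V(F)$ with $Y'\setminus V(G)$. Each of $Y$ and $Y'$ contains an open subset isomorphic to $\A^4$, whose complement is a union of rational threefolds. Let $U_0$ be the part of $Y\setminus V(F)$ that lies in both of these open subsets.

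We get two open embeddings of the affine variety $U_0\times\A^{n-4}$ into $\A^n\subseteq\PP^n$. By Lemmas~\ref{Lem.Types} and~\ref{Lem.NotBir}, each of the two complements has exactly one non-rational component. These components are birational to $S'\times\PP^{n-3}$ and to $S\times\PP^{n-3}$, and are thus not birational to each other.
\end{proof}

\section{Truncated Grothendieck groups and piecewise isomorphisms}

From now on, $C$ and $C'$ denote arbitrary irreducible smooth projective curves over $\kk$. A \emph{tower} is a composition of blow-ups of smooth projective threefolds along points and smooth irreducible curves. We use two results that hold in every characteristic \cite{CP08,CP09,Cut09}:
\begin{itemize}
\item Each irreducible variety of dimension at most three is birational to a smooth projective one.
\item Each rational map from a smooth projective threefold to a projective variety becomes a morphism after composition with a tower.
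\end{itemize}

Let $f\colon W\to X$ be a birational morphism of smooth projective threefolds. The second result, applied to $f^{-1}$, shows that
\begin{equation}\label{Eq.Dom}
\text{there is a birational morphism $g\colon Y\to W$ such that $fg$ is a tower.}
\end{equation}
Hence each exceptional prime divisor of $f$ is birational to $C\times\PP^1$ for a unique curve $C$, that we call its \emph{type}. We denote by $n_C(f)$ the number of exceptional prime divisors of type $C$.

Let $\KK_n$ be the abelian group generated by the isomorphism classes of varieties of dimension at most $n$, with relations $[X]=[Z]+[X\setminus Z]$ for $Z\subseteq X$ closed. The cokernel of $\KK_{n-1}\to\KK_n$ is the free abelian group on the birational classes of dimension $n$.

Let $\varphi\colon X\rat Y$ be a birational map of irreducible varieties of dimension $n$, that is an open embedding on $U\neq\varnothing$. Following \cite{LS24}, we set
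\[
\tc(\varphi)=[Y\setminus\varphi(U)]-[X\setminus U]\in\KK_{n-1}.
\]
This does not depend on $U$ and is additive under composition. In particular, the vanishing of $\tc$ on $\Bir(X)$ depends only on the birational class of $X$. The next lemma is known \cite{Zak17,LS24}, and we recall its proof.

\begin{lemma}\label{Lem.Inj}
If $\tc$ vanishes on $\Bir(X)$ for each irreducible variety $X$ of dimension $n$, then $\KK_{n-1}\to\KK_n$ is injective.
\end{lemma}

\begin{proof}
Choose a representative of each birational class of dimension $n$. For $Y$ irreducible of dimension $n$, set $\rho(Y)=\tc(\psi)$, where $\psi$ is a birational map from the representative to $Y$. By assumption, this does not depend on $\psi$. Moreover, $\rho(Y)=\rho(U)+[Y\setminus U]$ for each dense open subset $U\subseteq Y$.

For any $Y$ of dimension at most $n$, choose disjoint irreducible open subsets $Y_i$ of dimension $n$ such that $Y_0=Y\setminus\bigcup Y_i$ has smaller dimension. By the above, $\rho(Y)=[Y_0]+\sum\rho(Y_i)$ does not depend on this choice. It respects the relations and defines a left inverse $\KK_n\to\KK_{n-1}$.
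\end{proof}

The assumption holds for $n=1$. It holds for $n=2$, as a birational self-map of a smooth projective surface is a composition of as many blow-ups as blow-downs. Hence $\KK_2$ is free. A basis is formed by
\[
[\A^0],\quad[\A^1],\quad[\A^2],\qquad [C],\quad[C\times\A^1]\quad(\text{$C$ of genus at least one}),
\]
together with one surface in each non-ruled birational class.

We now compute $\tc$ for birational morphisms of threefolds. In place of weak factorisation, we use a complex in the spirit of the weight complexes of \cite{GS96}.

\begin{proposition}\label{Prop.Morphism}
Let $f\colon W\to X$ be a birational morphism of smooth projective threefolds. Then
\[
\tc(f)+\sum_C n_C(f)\,[C\times\A^1]\in\ZZ[\A^0]+\ZZ[\A^1]+\ZZ[\A^2],
\]
where the sum runs over the curves of genus at least one.
\end{proposition}

\begin{proof}
Choose a closed subset $Z\subseteq X$ of dimension at most one such that $f$ is an isomorphism over $X\setminus Z$. Then $\tc(f)=[Z]-[f^{-1}(Z)]$, and the coefficients of the two-dimensional basis elements are as claimed. We fix $C$ of genus at least one, and denote by $\lambda_C\colon\KK_2\to\ZZ$ the coefficient of $[C]$. We have to show that $\lambda_C([f^{-1}(Z)])=\lambda_C([Z])$.

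\textbf{(A)} We construct a complex. Let $V$ be a point, an irreducible curve, or an irreducible birationally ruled surface. We denote by $\tilde V$ a smooth projective model of $V$, and by $B(V)$ the image of $\tilde V$ in its Albanese variety. This is a point or a smooth curve. Set $\Phi(V)=\QQ$ if $B(V)\simeq C$, and $\Phi(V)=0$ otherwise.

A rational map $\tilde V'\rat\tilde V$ induces a morphism $B(V')\to B(V)$. We let it act on $\Phi$ by $1$ if this morphism is an isomorphism, and by $0$ otherwise. This is compatible with composition, as degrees multiply.

Let $\mathcal{Z}$ be the category of projective varieties of dimension at most two whose two-dimensional components are birationally ruled. For $Y\in\mathcal{Z}$ we define a complex $\Phi_\bullet(Y)$, in degrees $1$ and $0$, by
\[
\partial\colon\bigoplus_{S}\ \bigoplus_{\gamma\subseteq\tilde S}\Phi(\gamma)\longrightarrow\bigoplus_{V\subseteq Y}\Phi(V).
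\]
Here $V$ runs over the irreducible closed subsets of $Y$, $S$ over the two-dimensional components, and $\gamma$ over the irreducible curves of a desingularisation $\tilde S\to S$. Only non-rational curves contribute, so the choice of $\tilde S$ does not matter. On $\Phi(\gamma)$, the map $\partial$ is the difference of $\Phi(\gamma)\to\Phi(S)$ and $\Phi(\gamma)\to\Phi(\bar\gamma)$, where $\bar\gamma$ is the image of $\gamma$ in $Y$.

A morphism $h\colon Y'\to Y$ acts in degree $0$ by the maps $\Phi(V')\to\Phi(h(V'))$. In degree $1$, let $\gamma'\subseteq\tilde S'$. If $h(S')$ is a surface $S$, we choose $\tilde S'$ mapping to $\tilde S$, and send $\Phi(\gamma')$ to the summand of the image of $\gamma'$, or to zero if this image is a point. If $h(S')$ is not a surface, we send $\Phi(\gamma')$ to zero. In this case, the images of the two terms of $\partial$ cancel or are both zero. So $\Phi_\bullet$ is a functor from $\mathcal{Z}$ to complexes.

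Suppose that $h$ is an isomorphism over the complement of a closed subset $Y_0\subseteq Y$. The definition then shows that $h$ induces an isomorphism
\begin{equation}\label{Eq.Exc}
\Phi_\bullet(Y')/\Phi_\bullet(h^{-1}(Y_0))\simeq\Phi_\bullet(Y)/\Phi_\bullet(Y_0).
\end{equation}

\textbf{(B)} We show that the homology of $\Phi_\bullet(Y)$ has finite dimension and Euler characteristic $\lambda_C([Y])$. This is clear if $\dim Y\le1$. If $Y$ is a smooth irreducible surface, then $\partial$ is injective with cokernel $\Phi(Y)$. This gives the claim, because $[Y]$ is the sum of $[C'\times\PP^1]$ and a multiple of $[\A^1]$, where $Y$ is birational to $C'\times\PP^1$.

In general, let $Y'$ be the disjoint union of the surfaces $\tilde S$, and choose $Y_0$ of dimension at most one. The claim follows from \eqref{Eq.Exc} and from the relation $[Y']-[h^{-1}(Y_0)]=[Y]-[Y_0]$.

\textbf{(C)} Let $\pi$ be the blow-up of a point or of a smooth irreducible curve in a smooth projective threefold, and let $Y\in\mathcal{Z}$ be a closed subset of this threefold. Then $\pi^{-1}(Y)\in\mathcal{Z}$, and we claim that $\Phi_\bullet(\pi^{-1}(Y))\to\Phi_\bullet(Y)$ is a quasi-isomorphism.

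By \eqref{Eq.Exc}, we may replace $Y$ by its intersection with the centre. If this is finite, its preimage is a disjoint union of lines or a plane, and both complexes are zero. Otherwise $\pi^{-1}(Y)\to Y$ is a $\PP^1$-bundle over a smooth curve, and the claim follows from the computation in (B). By induction, the claim holds for towers.

\textbf{(D)} Applying \eqref{Eq.Dom} twice, we find birational morphisms
\[
W_2\xrightarrow{\ h\ }W_1\xrightarrow{\ g\ }W\xrightarrow{\ f\ }X
\]
such that $fg$ and $gh$ are towers. Consider the maps $h_*,g_*,f_*$ induced on the homology of $\Phi_\bullet$ of the preimages of $Z$. By (C), $f_*g_*$ and $g_*h_*$ are bijective. So $g_*$ is bijective, and so is $f_*$. We conclude by (B).
\end{proof}

\section{The answer in dimension three}

The main step towards Theorem~\ref{ThmB} is the following statement.

\begin{proposition}\label{Prop.Count}
Let $f_1,f_2\colon W\to X$ be birational morphisms between the same smooth projective threefolds. Then $n_C(f_1)=n_C(f_2)$ for each curve $C$ of genus at least one.
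\end{proposition}

We call a prime divisor \emph{vertical} if the Albanese morphism sends it to a point, and \emph{horizontal} otherwise. This does not depend on the smooth projective model. We write accordingly $n_C(f)=n_C^{v}(f)+n_C^{h}(f)$. Both terms are additive under composition.

\subsection{Threefolds that are not uniruled}

\begin{lemma}\label{Lem.NonUniruled}
Proposition~\ref{Prop.Count} holds if $X$ is not uniruled.
\end{lemma}

\begin{proof}
Let $H$ be very ample on $X$. We show that each $\psi\in\Bir(X)$ contracts at most $K_X\cdot H^2$ prime divisors.

Write $\psi=g_2g_1^{-1}$, where $g_1,g_2\colon Y\to X$ are birational morphisms and $Y$ is smooth and projective. Then $K_Y=g_2^*K_X+R$, where $R$ is effective and contains all exceptional divisors of $g_2$. The intersection of two general members of $|H|$ lies in the open set over which $g_1$ is an isomorphism. Let $\gamma\subseteq Y$ be its preimage.

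The curves $g_2(\gamma)$ pass through a general point of $X$. As $X$ is not uniruled, the theorem of Miyaoka and Mori \cite[Theorem~II.5.8]{Kol96}, which holds in any characteristic, gives $g_2^*K_X\cdot\gamma\ge0$. Hence $R\cdot\gamma\le K_Y\cdot\gamma=K_X\cdot H^2$. Each divisor contracted by $\psi$ contributes at least one to $R\cdot\gamma$, which proves the bound.

The coefficient of $[C\times\A^1]$ in $\tc$ is therefore a bounded homomorphism $\Bir(X)\to\ZZ$, and is thus zero. Its value at $f_2f_1^{-1}$ is $n_C(f_1)-n_C(f_2)$.
\end{proof}

\subsection{Vertical divisors}

In this subsection, all threefolds are smooth, projective and uniruled. We fix a prime $\ell$ that is invertible in $\kk$, write $H^i$ for \'etale cohomology with coefficients in $\QQ_\ell$, and omit Tate twists.

We identify $\Hom(J(C),J(C'))$ with the group of linear maps $H^1(C)\to H^1(C')$ induced by divisors on $C\times C'$. We denote by $u^\dagger$ the adjoint of $u$ for the cup products, which is its Rosati adjoint. For curves of genus at least one, we use three classical facts:
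\begin{enumerate}
\item[(J1)] $\Tr(u^\dagger u)$ is a positive integer if $u\ne0$ \cite[\S21]{Mum70}.
\item[(J2)] If $s\in\End(J(C))$ satisfies $s=s^\dagger=s^2$, then $s\in\{0,1\}$, as the theta divisor is irreducible.
\item[(J3)] If $u^\dagger u=1$ and $uu^\dagger=1$, then $C\simeq C'$, by Torelli's theorem.
\end{enumerate}
By (J2), the condition $u^\dagger u=1$ already implies $uu^\dagger=1$.

Let $W$ be a threefold. We call a linear map $\alpha\colon H^1(C)\to H^3(W)$ \emph{algebraic} if it is induced by a cycle of codimension two on $C\times W$ with integer coefficients. If $\beta\colon H^1(C')\to H^3(W)$ is also algebraic, we define $\pair{\beta}{\alpha}\colon H^1(C)\to H^1(C')$ by
\[
\int_{C'}y\cup\pair{\beta}{\alpha}(x)=-\int_W\beta(y)\cup\alpha(x).
\]
Up to sign, this is a composition of correspondences, so $\pair{\beta}{\alpha}\in\Hom(J(C),J(C'))$. We have $\pair{\alpha}{\beta}=\pair{\beta}{\alpha}^\dagger$ and $\pair{\beta v}{\alpha u}=v^\dagger\pair{\beta}{\alpha}u$. We set $q(\alpha)=\Tr\pair{\alpha}{\alpha}\in\ZZ$.

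Let $\pi\colon W\to X$ be the blow-up of a curve $C$, with exceptional divisor $j\colon E\to W$ and ruling $\rho\colon E\to C$. Then $e=j_*\rho^*$ is algebraic and $\pair{e}{e}=1$. Its image is the kernel of $\pi_*$, and is the orthogonal complement of $\pi^*H^3(X)$. The blow-up of a point does not change $H^3$.

\begin{definition}
We denote by $\MM(C,W)$ the group of algebraic maps $\alpha\colon H^1(C)\to H^3(W)$ such that $\alpha\cup D=0$ for all divisors $D$ on $W$. A \emph{unit of type $C$} is an element $\alpha\in\MM(C,W)$ with $\pair{\alpha}{\alpha}=1$, where $C$ has genus at least one.
\end{definition}

A birational morphism $f$ induces isomorphisms on $H^1$ and, by duality, on $H^5$. By the projection formula, $f^*$ and $f_*$ therefore preserve $\MM$.

The next lemma replaces the Hodge--Riemann relations.

\begin{lemma}\label{Lem.Pos}
We have $q(\alpha)\ge0$ for all $\alpha\in\MM(C,W)$.
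\end{lemma}

\begin{proof}
As $W$ is uniruled, there are a smooth projective surface $S$, a tower $Y\to S\times\PP^1$ and a generically finite surjective morphism $g\colon Y\to W$. Let $r\colon Y\to S$ be the projection. Let $D$ be the pull-back of a very ample divisor of $W$, and let $m>0$ be its degree on a general fibre of $r$. The map $\beta=g^*\alpha$ satisfies $\beta\cup D=0$ and $q(\beta)=\deg(g)\,q(\alpha)$. Set
\[
\theta=r^*r_*\beta\colon H^1(C)\to H^1(Y),\qquad\gamma=m\beta-D\cup\theta .
\]
As $\beta$ is orthogonal to $D\cup\theta$, we have $m^2q(\beta)=q(\gamma)-q(D\cup\theta)$.

By the projection formula, $r_*\gamma=0$. The kernel of $r_*$ on $H^3(Y)$ is the orthogonal sum of $r^*H^3(S)$ and of the images of the maps $e_i$ attached to the curves blown up. The cup product vanishes on $r^*H^3(S)$. With $u_i=\pair{e_i}{\gamma}$, we thus find $q(\gamma)=\sum\Tr(u_i^\dagger u_i)\ge0$.

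As $D$ has no base point, $D^2$ is represented by a sum of irreducible curves. Let $v_j$ be the restrictions of $\theta$ to their normalisations. Then $q(D\cup\theta)=-\sum\Tr(v_j^\dagger v_j)\le0$. Hence $q(\beta)\ge0$.
\end{proof}

\begin{lemma}\label{Lem.Units}
Let $W$ be a threefold.
\begin{enumerate}
\item\label{U1} If a unit of type $C$ is the sum of two orthogonal elements $\alpha_1,\alpha_2\in\MM(C,W)$, then one of them is a unit and the other satisfies $q=0$.
\item\label{U2} Being non-orthogonal is an equivalence relation on the units of $W$. It has finitely many classes, and equivalent units have isomorphic types.
\item\label{U3} If $\alpha,\beta$ are equivalent units and $\gamma\in\MM(C'',W)$ for some curve $C''$, then $\pair{\gamma}{\alpha}=0$ if and only if $\pair{\gamma}{\beta}=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(\ref{U1}): Let $s=\pair{\alpha_1}{\alpha_1}$, so that $1-s=\pair{\alpha_2}{\alpha_2}$. Left multiplication by $s$ is a self-adjoint endomorphism of the lattice $\End(J(C))$, for the positive definite form $\Tr(w^\dagger w')$. By Lemma~\ref{Lem.Pos},
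\[
\Tr(w^\dagger sw)=q(\alpha_1w)\ge0\quad\text{and}\quad\Tr(w^\dagger(1-s)w)=q(\alpha_2w)\ge0 .
\]
So its eigenvalues lie in $[0,1]$. The product of the non-zero ones is an integer, so they are all equal to $1$. Hence $s^2=s$, and we conclude by (J2).

(\ref{U2}) and (\ref{U3}): We first note that an element $\nu\in\MM(C,W)$ with $q(\nu)=0$ is orthogonal to each $\gamma\in\MM(C'',W)$. Indeed, for $w=\pair{\gamma}{\nu}$, Lemma~\ref{Lem.Pos} and the Cauchy--Schwarz inequality give $\Tr(w^\dagger w)=\Tr\pair{\gamma w}{\nu}=0$.

Let $\alpha,\beta$ be units with $u=\pair{\beta}{\alpha}\ne0$. The decomposition $\alpha=\beta u+(\alpha-\beta u)$ is orthogonal, and $q(\beta u)>0$. By (\ref{U1}), we have $u^\dagger u=1$ and $q(\alpha-\beta u)=0$. So $u$ is invertible, and the types are isomorphic by (J3). Moreover, $\pair{\gamma}{\alpha}=\pair{\gamma}{\beta}u$ for all $\gamma\in\MM(C'',W)$. This gives (\ref{U3}) and the transitivity. The number of classes is finite, as the images of pairwise orthogonal units are linearly independent in $H^3(W)$.
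\end{proof}

We denote by $a_C(W)$ the number of classes of units of type $C$.

\begin{proposition}\label{Prop.Vertical}
For each birational morphism $f\colon W\to X$ and each curve $C$ of genus at least one, we have $n_C^v(f)=a_C(W)-a_C(X)$.
\end{proposition}

\begin{proof}
Let $\alpha$ be a unit of $W$. We apply Lemma~\ref{Lem.Units}(\ref{U1}) to $\alpha=f^*f_*\alpha+(\alpha-f^*f_*\alpha)$. It shows that $\alpha$ is equivalent either to the pull-back of a unit of $X$, or to a unit killed by $f_*$. Units of these two kinds are orthogonal. So $a_C(f):=a_C(W)-a_C(X)$ is the number of classes of type $C$ of the second kind.

\textbf{(A)} Suppose that $f$ is the blow-up of a curve $C'$, with exceptional divisor $E$ and associated map $e$. For $\theta\in H^1(W)$ and a divisor $D$, we have
\[
\int_We(x)\cup D\cup\theta=\int_E\rho^*x\cup D|_E\cup\theta|_E .
\]
If $E$ is vertical, then $\theta|_E=0$, so $e\in\MM(C',W)$. If $E$ is horizontal, some $\theta|_E$ is non-zero, and the choice $D=E$ shows that $e\notin\MM(C',W)$.

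A unit $\alpha$ killed by $f_*$ equals $eu$, where $u=\pair{e}{\alpha}$ satisfies $u^\dagger u=1$. Then $e=\alpha u^\dagger$ is a unit equivalent to $\alpha$. This proves the proposition for the blow-up of a curve. It is clear for the blow-up of a point, and thus holds for towers.

\textbf{(B)} Let $f$ be arbitrary, and choose $g\colon Y\to W$ as in \eqref{Eq.Dom}. We show that $a_C(g)\ge n^v_C(g)$.

Let $E\subseteq Y$ be a vertical exceptional divisor of $g$, of type $C$. It is also exceptional for the tower $fg$. Let $Y_i$ be the stage of the tower at which it appears, let $e$ be the unit of $Y_i$ given by this blow-up, and let $h\colon Y\to Y_i$ be the projection. The units $e_E=h^*e$, for the different divisors $E$, are pairwise orthogonal. So it suffices to see that $e_E$ is not equivalent to $g^*\beta$ for any unit $\beta$ of $W$.

Let $j\colon\tilde E\to Y$ be a desingularisation of $E$, with ruling $\rho\colon\tilde E\to C$, and set $\gamma=j_*\rho^*$. As $E$ is vertical, $\gamma\in\MM(C,Y)$. Since $h_*\gamma=e$, we have $\pair{\gamma}{e_E}=1$. On the other hand, $g(E)$ has dimension at most one, so $j^*g^*$ vanishes on $H^3(W)$, and $\pair{\gamma}{g^*\beta}=0$. We conclude by Lemma~\ref{Lem.Units}(\ref{U3}).

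\textbf{(C)} By (A) and (B),
\[
a_C(f)=a_C(fg)-a_C(g)\le n^v_C(fg)-n_C^v(g)=n_C^v(f).
\]
This inequality holds for every birational morphism, hence also for $g$. So $a_C(g)=n^v_C(g)$, and the inequality is an equality.
\end{proof}

\subsection{Horizontal divisors}

Horizontal divisors arise from blow-ups of closed points on regular schemes of dimension two. For surfaces over perfect fields, the centres of such blow-ups are studied in \cite{LSZ23}. Our residue fields may be imperfect, and we use instead Eichler's theorem \cite[Ch.~II, \S6]{MH73}: a definite lattice is in a unique way an orthogonal sum of indecomposable sublattices.

\begin{proposition}\label{Prop.Horizontal}
Let $C$ be a curve of genus at least one. One can attach to each smooth projective uniruled threefold $X$ an integer $b_C(X)$, depending only on its isomorphism class, such that $n_C^h(f)=b_C(W)-b_C(X)$ for each birational morphism $f\colon W\to X$.
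\end{proposition}

\begin{proof}
Let $X\to T$ be the Stein factorisation of the Albanese morphism. The composition $W\to X\to T$ is the corresponding morphism for $W$. It contracts all rational curves. So $\dim T\le2$, and each horizontal exceptional divisor is sent onto an irreducible curve $\Gamma\subseteq T$.

\textbf{(A)} We fix any irreducible curve $\Gamma\subseteq T$, with function field $L$. The ring $R=\OO_{T,\Gamma}$ is equal to $L$ if $\dim T=1$, and is a discrete valuation ring with residue field $L$ if $\dim T=2$. The morphism $W_R\to X_R$ is a proper birational morphism of regular schemes of dimension two. It is thus a composition of blow-ups of closed points \cite[Tag~0C5R]{Stacks}. These points correspond to the exceptional divisors of $f$ that are sent onto $\Gamma$. Such a divisor has type $C$ if and only if the residue field of the point is $\kk$-isomorphic to $\kk(C)$.

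Let $L^s$ be a separable closure of $L$, with Galois group $\mathcal{G}$. To a finite extension $L'/L$ we attach the transitive $\mathcal{G}$-set $\Omega=\Spec(L'\otimes_LL^s)$ and the inseparable degree $\iota$. The pair $(\Omega,\iota)$ determines $L'/L$. Indeed, $\Omega$ determines the separable closure $L_1$ of $L$ in $L'$, and $L'=L_1^{1/\iota}$ because $L_1$ is the function field of a curve over a perfect field.

\textbf{(B)} Let $X^{sh}$ be the base change of $X_R$ to the strict henselisation of $R$. It is a regular scheme. Let $N$ be the free abelian group on the irreducible curves of its closed fibre, modulo the radical of the intersection form. This is a lattice of finite rank with an action of $\mathcal{G}$. Let $\Lambda\subseteq N$ be the orthogonal complement of the invariant sublattice $N^{\mathcal{G}}$.

The lattice $\Lambda$ is negative definite. If $\dim T=1$, this follows from the Hodge index theorem, as $N^{\mathcal{G}}$ contains an ample class. If $\dim T=2$, then $N$ itself is negative definite, by Zariski's lemma \cite[Theorem~9.1.23]{Liu02}.

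The blow-up of a closed point with invariants $(\Omega,\iota)$ replaces $N$ by the orthogonal sum $N\oplus\ZZ^\Omega$, where the basis vectors of $\ZZ^\Omega$ are orthogonal and have square $-\iota$. It thus replaces $\Lambda$ by $\Lambda\oplus A(\Omega,\iota)$, where $A(\Omega,\iota)\subseteq\ZZ^\Omega$ consists of the vectors with coordinate sum zero.

Suppose that $|\Omega|\ge2$. Then $A(\Omega,\iota)$ is the root lattice of type $A_{|\Omega|-1}$, with its form multiplied by $-\iota$, and is indecomposable. With its action of $\mathcal{G}$, it determines $(\Omega,\iota)$. Indeed, $\iota$ is determined by the shortest vectors. An isometry $A(\Omega,\iota)\to A(\Omega',\iota)$ is, up to sign, induced by a bijection $\Omega\to\Omega'$. If the isometry is equivariant, then so is the bijection, as the symmetric group of $\Omega$ acts faithfully on $A(\Omega,\iota)$.

\textbf{(C)} For $|\Omega|\ge2$, let $b(\Omega,\iota)$ be the number of indecomposable summands of $\Lambda$ that are $\mathcal{G}$-stable and equivariantly isometric to $A(\Omega,\iota)$. By Eichler's theorem and (B), this number increases by one if we blow up a point with invariants $(\Omega,\iota)$, and does not change under other blow-ups.

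It remains to treat the one-point set $\ast$. For a power $\iota>1$ of the characteristic, let $\nu_\iota$ be the number of summands $\ZZ/\iota\ZZ$ in the primary decomposition of the discriminant group $N^\vee/N$. Set $\nu_1=\operatorname{rank}N-\sum_{\iota>1}\nu_\iota$. A blow-up with invariants $(\Omega,\iota)$ increases $\nu_\iota$ by $|\Omega|$ and does not change the other $\nu_{\iota'}$. So
\[
b(\ast,\iota)=\nu_\iota-\sum_{|\Omega|\ge2}|\Omega|\,b(\Omega,\iota)
\]
increases by one under a blow-up with invariants $(\ast,\iota)$, and does not change under other blow-ups.

\textbf{(D)} Let $b_C(X)$ be the sum of the numbers $b(\Omega,\iota)$, over all curves $\Gamma\subseteq T$ and all isomorphism classes of finite extensions $L'/\kk(\Gamma)$ with $L'$ being $\kk$-isomorphic to $\kk(C)$.

This sum is finite. Each $\Gamma$ gives finitely many non-zero terms. If $\dim T=2$, the generic fibre of $X\to T$ is geometrically irreducible, so $N=0$ for all but finitely many $\Gamma$. The result now follows from (A) and (C).
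\end{proof}

\subsection{Piecewise isomorphisms in dimension three}\label{Sub.ProofB}

\begin{proof}[Proof of Proposition~\ref{Prop.Count}]
By Lemma~\ref{Lem.NonUniruled}, we may assume that $X$ is uniruled. Propositions~\ref{Prop.Vertical} and~\ref{Prop.Horizontal} then give
\[
n_C(f_i)=a_C(W)+b_C(W)-a_C(X)-b_C(X),
\]
which does not depend on $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmB}]
Let $\varphi$ be a birational self-map of a smooth projective threefold. Write $\varphi=f_2f_1^{-1}$, with $f_1,f_2$ as in Proposition~\ref{Prop.Count}. By Propositions~\ref{Prop.Morphism} and~\ref{Prop.Count},
\[
\tc(\varphi)=\tc(f_2)-\tc(f_1)=m_0[\A^0]+m_1[\A^1]+m_2[\A^2]\quad\text{in }\KK_2,
\]
for some integers $m_i$. By definition, $\tc(\varphi)$ vanishes in the Grothendieck ring of varieties. The Euler--Poincar\'e polynomial is defined on this ring in any characteristic and sends $[\A^i]$ to $t^{2i}$ \cite[Ch.~2, \S3.5]{CLNS18}. Hence all $m_i$ are zero. By Lemma~\ref{Lem.Inj} and the remarks following it, the maps $\KK_0\to\KK_1\to\KK_2\to\KK_3$ are injective.

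The assumption of the theorem gives $[Z]=[Z']$ in $\KK_3$. We show by induction on $n\le3$ that two varieties of dimension at most $n$ with the same class in $\KK_n$ are piecewise isomorphic. This is clear for $n=0$. For $n\ge1$, their $n$-dimensional components are birational in pairs. We can thus remove isomorphic open subsets, so that the remaining closed subsets have dimension less than $n$. These have the same class in $\KK_n$, hence in $\KK_{n-1}$, and are piecewise isomorphic by induction.
\end{proof}

\end{document}
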